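\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bsa}{{\boldsymbol a}}
\newcommand{\bss}{{\boldsymbol s}}
\newcommand{\bsu}{{\boldsymbol u}}
\newcommand{\bsy}{{\boldsymbol y}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\dd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\col}{\colon}
\newcommand{\lot}{\otimes^{\mathbf L}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\depth}{\operatorname{depth}}

\theoremstyle{plain}
\newtheorem*{first}{Theorem I}
\newtheorem*{second}{Theorem II}
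\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{exa}{Examples}
\theoremstyle{remark}
\newtheorem*{conjecture}{Andr\'e's Conjecture}

\begin{document}

\title[Flat homomorphisms that are not almost small]
{Flat local homomorphisms that are not almost small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1982 Michel Andr\'e conjectured that the deviations of local rings are
additive along flat local homomorphisms in all degrees $n\ge3$.
Equivalently, every flat local homomorphism should be almost small. He had
proved this in residual characteristic $2$. We show that the conjecture
fails in every odd characteristic and in every degree $n\ge3$. Moreover,
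every artinian local ring $(R,\fm)$ of prime characteristic $p$ with
$\fm^{p-1}=0$ has a finite flat local extension that kills $\pi_3(R)$.
Thus the conjecture holds over such a ring only when it is a complete
intersection.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\vf\col(R,\fm,k)\to(S,\fn,l)$ be a flat local homomorphism of
commutative noetherian local rings.

Write $\pi_n(R)$ for the degree $n$ indecomposables of the divided power
algebra $\Tor^R(k,k)$. The rank $\ve_n(R)$ of this vector space is the
$n$th \emph{deviation} of $R$. The deviations determine the Betti numbers
of $k$, and they detect singularities: $R$ is regular precisely when
$\ve_2(R)=0$, and is a complete intersection precisely when $\ve_3(R)=0$.
Three classical results compare the deviations of $S$ with those of the
base $R$ and the fiber $S/\fm S$. The first is due to Avramov \cite{cid},
and the other two to Andr\'e \cite{add}, \cite{two}.
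\begin{enumerate}[{\rm(A)}]
\item
For each $i\ge1$ there is an exact sequence
\begin{align*}
0\to\pi_{2i}(R)\otimes_kl&\to\pi_{2i}(S)\to\pi_{2i}(S/\fm S)\\
&\xrightarrow{\ \eth_{2i}\ }\pi_{2i-1}(R)\otimes_kl\to\pi_{2i-1}(S)
\to\pi_{2i-1}(S/\fm S)\to0\,.
\end{align*}
\item
$\sum_{i\ge1}\rank\eth_{2i}\le\edim(S/\fm S)-\depth(S/\fm S)$.
\item
If $k$ has characteristic $2$, then $\eth_{2i}=0$ for all $i\ge2$.
\end{enumerate}

By (A), for $n=2i-1$ and for $n=2i$ one has
\[
\ve_n(S)=\ve_n(R)+\ve_n(S/\fm S)-\rank\eth_{2i}\,,
\]
and by (B) the correction term vanishes for almost all $i$. The map
$\eth_2$ is often nonzero, since it records the generators of $\fm$ that
fall into $\fn^2$. Andr\'e \cite{add} predicted that no other correction
is ever needed.

\begin{conjecture}
If $\vf$ is flat, then $\eth_{2i}=0$ for all $i\ge2$.
\end{conjecture}

Avramov and Iyengar \cite{AI} call a local homomorphism \emph{almost
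small} when the kernel of the map it induces on Tor algebras is generated
in degree $1$. This holds if and only if $\pi_n(\vf)$ is injective for all
$n\ge2$. They used such maps to prove Quillen's conjecture on cotangent
homology for algebra retracts, and they observed in \cite[(4.7)]{AI} that
Andr\'e's Conjecture asks for all flat maps to be almost small.

Quillen's conjecture has recently been settled in positive characteristic;
see Sch\"urg \cite{Sc} and the work cited there. On Andr\'e's Conjecture
less is known. Avramov, Foxby, and Halperin \cite{AFH} extended (A) and
(B) to maps of finite flat dimension, and Jacobsson \cite{Ja} studied the
connecting maps through the Yoneda algebra of the fiber. We know of no
earlier proof or counterexample in any characteristic other than $2$.

We disprove the conjecture in all odd characteristics. The base ring of a
counterexample can be prescribed, subject to a bound on its Loewy length.

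\begin{first}
Let $(R,\fm,k)$ be an artinian local ring of prime characteristic $p$ with
$\fm^{p-1}=0$. There exists a finite flat local homomorphism
$\vf\col R\to S$ with
\[
\pi_3(\vf)=0\,.
\]
Consequently, the following conditions are equivalent.
\begin{enumerate}[{\quad\rm(i)}]
\item
Every flat local homomorphism with source $R$ is almost small.
\item
$\ve_3(S)=\ve_3(R)+\ve_3(S/\fm S)$ for every finite flat local
$R$-algebra $S$.
\item
$R$ is a complete intersection.
\end{enumerate}
\end{first}

The theorem comes from a statement about the Koszul complex $K^R$ on a
minimal generating set of $\fm$. There are natural maps
$\sigma_n\col\HH_{n-1}(K^R)\to\pi_n(R)$, recalled in \ref{suspension}, and
$\sigma_3$ is surjective. We prove that Koszul cycles of even degree can
be made to bound in flat extensions.

\begin{second}
Let $R$ be an artinian local ring of prime characteristic $p$, and let
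$n\ge3$ be odd. Let $z\in K^R_{n-1}$ be a cycle whose coefficients
generate an ideal $\fe$ with $\fe^{p-1}=0$.

There exist a finite flat local homomorphism $\vf\col R\to S$, bijective
on residue fields, and a morphism of DG algebras $K^R\to K^S$ that extends
$\vf$ and maps $z$ to a boundary. In particular, $\pi_n(\vf)$ annihilates
$\sigma_n(z)$.
\end{second}

When $p=2$ the hypothesis forces $z=0$, so there is no conflict with (C).
When $p$ is odd, any finite number of connecting maps can be nonzero at
once, and their ranks can be arbitrarily large.

\begin{exa}
Let $k$ be a field of odd characteristic, and set
\[
R=k[x_1,\dots,x_\nu]/(x_1,\dots,x_\nu)^2\,.
\]
Corollary \ref{square zero} provides a finite flat local $R$-algebra $S$
with
\[
\rank\eth_{2i}\ge(2i-2)\binom{\nu+1}{2i-1}
\qquad\text{for all}\quad i\ge2\,.
\]
Thus additivity of deviations fails in degrees $2i-1$ and $2i$ as soon as
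$\nu\ge2i-2$. In particular, it fails over the ring $k[x,y]/(x,y)^2$ of
length $3$.
\end{exa}

Our method does not decide the conjecture in characteristic zero; see
Remark \ref{char zero}. It also gives no useful bound on the length of
$S$.

The paper is organized as follows. It is easy to kill a cycle of even
degree in a DG algebra that is finite free over $R$: one adjoins an
exterior variable. The work lies in passing from this DG algebra to a
flat \emph{ring}.

Section \ref{Koszul cycles} relates Koszul homology to the spaces
$\pi_n(R)$. In Section \ref{Universal algebras} we introduce the universal
rings $B_I$ over which a given cycle bounds in a Koszul complex with
additional variables. They are forcing algebras in the sense of Hochster
\cite{Ho}. We show that they are free over the base in a range of weights
that grows with the number of variables.

In Section \ref{Truncations} we approximate $B_I$ by complexes of
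$B_I$-modules that are perfect over the base, with amplitude independent
of the accuracy of the approximation. This uses Thomason's classification
\cite{Th} of dense subcategories.

Section \ref{Amplitude} contains the central argument. Adding one variable
allows us to deform a complex, and in characteristic $p$ we use this
freedom to lower the amplitude by one. Repetition yields $B_I$-modules
that are finite free over the base. In Section \ref{Uniform covers} we
bound their Loewy lengths independently of $I$.

In Section \ref{Square-zero extensions} these modules are used to turn an
approximation of $B_I$ into a flat algebra. The step-by-step removal of
homology there is modeled on the construction of modules of finite
projective dimension from perfect complexes by Roberts and Srinivas
\cite{RS}; compare also Ma \cite{Ma}. Theorems I and II are deduced in
Section \ref{Flat local homomorphisms}.

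\section{Koszul cycles}
\label{Koszul cycles}

In this section $(R,\fm,k)$ is a noetherian local ring. For DG algebras
and divided powers we refer to \cite[\S1]{AI} and \cite[\S6]{res}.

\begin{chunk}
\label{suspension}
Let $R\langle Y\rangle$ be an acyclic closure of $k$. Thus
$R\langle Y_1\rangle=K^R$, and for $n\ge2$ the set $\dd(Y_n)$ minimally
generates $\HH_{n-1}(R\langle Y_{<n}\rangle)$. By the theorem of Gulliksen
and Schoeller \cite[(6.3.4)]{res}, this is a minimal free resolution of
$k$. Hence $\pi_n(R)=kY_n$.

Let $n\ge2$. A cycle $z\in K^R_{n-1}$ has the form $\dd(y)$ with
$y\in R\langle Y\rangle_n$, and we let $\sigma_n(z)$ denote the class of
$y$ in $\pi_n(R)$. By minimality it does not depend on the choice of $y$.
It is zero when $z$ bounds in $K^R$, because the elements of $K^R_n$ are
decomposable. We obtain a map
\[
\sigma_n\col\HH_{n-1}(K^R)\longrightarrow\pi_n(R)\,.
\]

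Let $\vf\col R\to S$ be a local homomorphism, and let
$\kappa\col K^R\to K^S$ be a morphism of DG algebras extending it. The map
$\kappa$ preserves divided powers, so it extends to a morphism of acyclic
closures that preserves them as well; see \cite[(1.7)]{AI}. It follows
that
\begin{equation}
\label{natural}
\pi_n(\vf)(\sigma_n(z)\otimes1)=\sigma_n(\kappa(z))\,.
\end{equation}
In particular, $\sigma_n$ does not depend on the acyclic closure.
\end{chunk}

The following facts are well known. We include the short proofs.

\begin{lemma}
\label{detection}
The map $\sigma_3$ is surjective.

If $R=k[x_1,\dots,x_\nu]/(x_1,\dots,x_\nu)^2$, then $\sigma_n$ is
injective for every $n\ge2$, and its source has rank
$(n-1)\binom{\nu+1}{n}$.
\end{lemma}

\begin{proof}
For $y\in Y_3$ write $\dd(y)=z+\sum r_iy_i$ with $z\in K^R_2$, $r_i\in R$,
and $y_i\in Y_2$. The class of $\sum r_i\dd(y_i)$ in $\HH_1(K^R)$ is zero,
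so each $r_i$ lies in $\fm$. Choose $b_i\in K^R_1$ with $\dd(b_i)=r_i$.
The element $y-\sum b_iy_i$ has the same class as $y$ in $\pi_3(R)$, and
its boundary lies in $K^R_2$. Thus $\sigma_3$ is surjective.

Now let $R$ be the displayed ring. For $j\ge1$ the cycles in $K^R_j$ form
the space $\fm K^R_j$, so $\HH_j(K^R)$ has rank
$\nu\binom\nu j-\binom\nu{j+1}=j\binom{\nu+1}{j+1}$. Choose a graded
complement $N$ to the boundaries in $\fm K^R_{\ge1}$. Then $Z=k\oplus N$
is a DG subalgebra of $K^R$ with $N^2=0$, and the inclusion is a
quasiisomorphism.

Give $Z$ a second grading, by length, in which $N$ has length $1$. Form
$Z\langle Y_{\ge2}\rangle$ by killing, degree by degree, bases of the
homology that are homogeneous for length. All the variables have positive
length. Base change along $Z\to K^R$ preserves homology at every stage, so
it produces an acyclic closure of $k$ over $R$. A nonzero $z\in N$ is the
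boundary of an element of length $1$, hence of an element of
$N\oplus kY_{\ge2}$. As $\dd(N)=0$, the component in $kY_{\ge2}$ is
nonzero. Thus $\sigma_n(z)\ne0$.
\end{proof}

\section{Universal algebras}
\label{Universal algebras}

From here through Section \ref{Square-zero extensions} we work over a
graded base ring. The general case is obtained by base change in Section
\ref{Flat local homomorphisms}.

\begin{chunk}
\label{conventions}
Internal gradings are called \emph{weights}, and the word \emph{degree} is
reserved for the homological grading. If $M$ is a graded module or a
complex of graded modules, then $M^{\ge b}$ is its part of weight at least
$b$, and $M^{<b}=M/M^{\ge b}$. A module is \emph{free below weight $b$} if
it receives a homogeneous map from a graded free module that is bijective
in weights less than $b$.

A complex \emph{lies in} $[a,b]$ if its homology is concentrated in those
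degrees. We write $\Sigma$ for the shift. The \emph{fiber} of a morphism
is $\Sigma^{-1}$ of its cone. The middle term of an exact triangle
$M'\to M\to M''\to$ is an \emph{extension} of the outer terms. An
\emph{iterated extension} of complexes from a given set is obtained from
one or more of them by forming finitely many extensions.

We use the Acyclicity Lemma \cite[(1.8)]{PS} in the following form. Let
$0\to G_t\to\dots\to G_0\to0$ be a complex of finite free modules over a
polynomial ring in at least $t$ variables over a field. If its homology in
positive degrees vanishes whenever one variable is inverted, then that
homology is zero.
\end{chunk}

\begin{chunk}
\label{setup}
Let $k$ be a field of odd characteristic $p$, and let $n\ge3$ be odd. Let
$R$ be a commutative $k$-algebra of finite rank, graded in non-negative
weights, with $k$ in weight $0$. Let $\bsu=u_1,\dots,u_\nu$ be elements of
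weight $1$. Let $K=K(\bsu;R)$ be their Koszul complex, with exterior
generators $\xi_i$ of weight $1$.

We fix a cycle $e\in K_{n-1}$ whose coefficients have weight $n$ and lie
in a homogeneous ideal $\fe$. We assume that
\begin{enumerate}[\rm\quad(a)]
\item
$\fe^{p-1}=0$;
\item
$1\otimes e-e\otimes1=\dd(h)$ for some homogeneous
$h\in\fe(K\otimes_RK)$.
\end{enumerate}

Since $R$ is artinian and local, a perfect complex $M$ that lies in
$[a,b]$ has its minimal free resolution concentrated in degrees
$a,\dots,b$. In particular, a finite module that is perfect is free. We
write $\beta_i(M)$ for the ranks in the minimal resolution, and set
$\chi(M)=\sum(-1)^i\beta_i(M)$.
\end{chunk}

\begin{chunk}
\label{universal}
Let $I$ be a finite set of integers greater than $\nu$, and let
$\bss_I=(s_i)_{i\in I}$ be indeterminates of weight $1$. Set
$T_I=R[\bss_I]$ and $\bsa_I=(\bsu,\bss_I)$. The complex $K(\bsa_I;T_I)$
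has a basis $\xi_\alpha$, indexed by the subsets $\alpha$ of
$\{1,\dots,\nu\}\cup I$. For $|\alpha|=n$ take indeterminates $W_\alpha$
of weight $n-1$, write $W=\sum W_\alpha\xi_\alpha$, and set
\[
B_I=T_I[W_\alpha]\big/\big(\text{coefficients of }\dd(W)-e\big)\,.
\]
Thus $e$ is a boundary in $K(\bsa_I;B_I)$.

For $J\subseteq I$ there are surjections of graded $R$-algebras
\[
B_I\longrightarrow B_J[\bss_{I\smallsetminus J}]\longrightarrow B_J\,.
\]
The first kills each $W_\alpha$ for which $\alpha$ meets
$I\smallsetminus J$, and the second kills $\bss_{I\smallsetminus J}$. By
means of these maps we regard complexes over $B_J$ as complexes over
$B_I$, and call this \emph{enlarging the index set}. Up to isomorphism,
the map $B_I\to B_J$ depends only on $|I|$ and $|J|$.

A $B_I$-module is \emph{punctual} if it is finitely generated and is
annihilated by $B_I^{\ge r}$ for some $r$. Such a module need not be
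graded. A complex of $B_I$-modules is \emph{good} if its total homology is
punctual and it is perfect over $R$.
\end{chunk}

\begin{chunk}
\label{linear}
We also need the homogeneous version of the equations defining $B_I$. Let
$Q_I$ be the polynomial ring over $k$ on $\nu+|I|$ variables, mapped to
the elements $\bsa_I$ of $T_I$. Let $L_I$ be the $Q_I$-dual of the part in
degrees at most $n$ of the Koszul complex on these variables, shifted into
degrees $0,\dots,n$. It has a basis $v_\alpha$ with $|\alpha|\le n$, where
$v_\alpha$ has degree $n-|\alpha|$ and weight $2n-1-|\alpha|$. Set
\[
P_I=\HH_0(L_I)\quad\text{and}\quad
F_I=\Sym_{Q_I}(P_I)=Q_I[W_\alpha]\big/
\big(\text{coefficients of }\dd(W)\big)\,.
\]
When a variable of $Q_I$ is inverted the Koszul complex becomes
contractible, so $L_I$ becomes homotopy equivalent to a projective module
in degree $0$.

Following Dold and Puppe \cite{DP}, apply $\Sym^j$ to the simplicial
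module corresponding to $L_I$, and factor out the degenerate elements. The
result is a complex $L_I^{(j)}$ of finite free $Q_I$-modules, with the
non-degenerate monomials as a basis. It is concentrated in degrees
$0,\dots,nj$, and $\HH_0(L^{(j)}_I)=\Sym^jP_I$. The construction commutes
with base change and preserves homotopy equivalences.
\end{chunk}

\begin{lemma}
\label{powers}
If $J\subseteq I$ and $|I\smallsetminus J|\ge nj$, then $L^{(j)}_I$ is a
resolution of $\Sym^jP_I$, and this module is free over $Q_J$.
\end{lemma}

\begin{proof}
By \ref{linear}, the Acyclicity Lemma applies to $L^{(j)}_I$ over $Q_I$,
and to $L^{(j)}_I\otimes_{Q_J}k$ over $k[\bss_{I\smallsetminus J}]$. The
first complex is therefore a resolution, and the second shows that
$\Tor_1^{Q_J}(\Sym^jP_I,k)=0$. A graded module that is bounded below and
has this property is free.
\end{proof}

\begin{proposition}
\label{stable}
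Assume $\varnothing\ne J\subseteq I$ and $|I\smallsetminus J|\ge nb$.
\begin{enumerate}[\rm(1)]
\item
Below weight $b$, the ring $F_I$ is free over $Q_J$, and the ring $B_I$ is
free over $T_J$, hence over $R$.
\item
In weights less than $b$, the filtration of $B_I$ by degree in the
$W_\alpha$ has subquotients $T_I\otimes_{Q_I}\Sym^jP_I$ for $0\le j<b$.
These are resolved by $T_I\otimes_{Q_I}L_I^{(j)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The module $\Sym^jP_I$ is concentrated in weights at least $j$, so the
assertion on $F_I$ follows from Lemma \ref{powers}. We have
$T_I\otimes_{Q_I}-=T_J\otimes_{Q_J}-$. For $j\le b$ the same lemma thus
shows that $T_I\otimes_{Q_I}\Sym^jP_I$ is free over $T_J$ and has the
stated resolution.

Let $B_{(j)}$ be the $T_I$-module of polynomials of degree at most $j$ in
the $W_\alpha$, modulo the products of the defining relations of $B_I$
with polynomials of degree at most $j-1$. There are exact sequences
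\[
B_{(j-1)}\longrightarrow B_{(j)}\longrightarrow
T_I\otimes_{Q_I}\Sym^jP_I\longrightarrow0\,.
\]
Choose $i\in J$. After $s_i$ is inverted one has $e=\dd(s_i^{-1}\xi_ie)$,
so a translation of the $W_\alpha$ turns the relations into linear forms.
The left-hand map therefore becomes injective. If $B_{(j-1)}$ is free over
$T_J$, then it has no $s_i$-torsion, and the map is injective already.

By induction, for $j\le b$ these sequences are short exact and $B_{(j)}$
is free over $T_J$. Finally, $B_{(b)}\to B_I$ is bijective in weights less
than $b$.
\end{proof}

\section{Truncations}
\label{Truncations}

Adjoin to $K$ an exterior variable $w$ of degree $n$ and weight $2n-1$,
and set
\[
A=K[w\mid\dd(w)=e]\,.
\]
This DG algebra is a finite free complex over $R$, with $A_0=R$. We first
show that $B_I$ acts on it, up to quasiisomorphism. This is the only use
of hypotheses (a) and (b) of \ref{setup}.

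\begin{proposition}
\label{seed}
If $|I|\ge n(p-1)$, then there are a complex $X$ of graded $B_I$-modules,
in non-negative degrees and weights, and a $T_I$-linear quasiisomorphism
$A\otimes_RT_I\to X$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the free graded-commutative $T_I$-algebra on the
symbols $v_\alpha$ of \ref{linear}. Define a derivation $\dd$ on it by the
equation
\[
\dd\Big(\sum_{|\alpha|\le n}v_\alpha\otimes\xi_\alpha\Big)=1\otimes e
\quad\text{in}\quad\mathcal B\otimes_{T_I}K(\bsa_I;T_I)\,.
\]
As $e$ is a cycle, $\dd^2=0$. Up to signs, $\dd(v_\alpha)$ is given by the
differential of $L_I$, plus the coefficient of $\xi_\alpha$ in $e$. In
particular $\HH_0(\mathcal B)=B_I$, and $\fe$ together with the $v_\alpha$
generates a DG ideal $\mathcal J$.

Filter $\mathcal D=\mathcal B/\mathcal J^p$ by polynomial degree in the
$v_\alpha$. The subquotients are
\[
(T_I/\fe^{p-j}T_I)\otimes_{Q_I}\Sym^j(L_I)\qquad\text{for}\quad0\le j<p\,,
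\]
where $\Sym^j$ now denotes the graded symmetric power. Since $j!$ is
invertible, $\Sym^j(L_I)$ is a direct summand of $L_I^{\otimes j}$. Each
subquotient is thus a finite free complex over $k[\bss_I]$, of length at
most $n(p-1)$, whose homology in positive degrees vanishes when any $s_i$
is inverted. By the Acyclicity Lemma, $\mathcal D\to\HH_0(\mathcal D)$ is
a quasiisomorphism. The ring $\HH_0(\mathcal D)$ is a quotient of $B_I$.

By hypothesis (b), the element $w\otimes1+h$ of $A\otimes_RK(\bsa_I;T_I)$
has boundary $1\otimes e$. Its coefficients therefore define a morphism of
DG $T_I$-algebras $\mathcal B\to A\otimes_RT_I$, which takes $\mathcal J$
into $(\fe,w)$. Since $w^2=0$, hypothesis (a) gives $(\fe,w)^p=0$. Hence
$A\otimes_RT_I$ is a DG module over $\mathcal D$.

Choose a semifree resolution of this DG module in non-negative degrees and
weights, and let $X$ be its base change to $\HH_0(\mathcal D)$. Then $X$
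is isomorphic to $A\otimes_RT_I$ in the derived category of graded
$T_I$-modules. As $A\otimes_RT_I$ is a finite free complex, the
isomorphism is realized by a chain map.
\end{proof}

\begin{chunk}
\label{xbar}
We fix a set $I_0$ with $|I_0|=n(p-1)$, and a complex $X$ over $B_{I_0}$
as above. The complex $\overline X=K(\bss_{I_0};X)$ is good, and over $R$
it is isomorphic to $A$.
\end{chunk}

The next lemma is the usual descent argument for a nilpotent ideal.

\begin{lemma}
\label{summand}
There is a finite complex $L'$ of graded free $R$-modules such that
$R\oplus\Sigma L'$ is an iterated extension of complexes $\Sigma^iA(-j)$
with $i\ge0$.
\end{lemma}

\begin{proof}
Set $L=\Sigma^{-1}(A/A_0)$. This complex is concentrated in non-negative
degrees, and $A$ is the cone of a chain map $\iota\col L\to R$ with image
$(\bsu)$. If $(\bsu)^t=0$, then $\iota^{\otimes t}\col L^{\otimes t}\to R$
is zero, so its cone is $R\oplus\Sigma L^{\otimes t}$. This cone is also
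an iterated extension of the cones $A\otimes_RL^{\otimes j}$ of the maps
$\iota\otimes L^{\otimes j}$, for $0\le j<t$. Each of these is an iterated
extension of the required kind.
\end{proof}

\begin{definition}
\label{truncatable}
Let $\mathcal P$ be the homotopy category of bounded complexes of graded
free $R$-modules that are bounded below in weight and have finite rank
over $k$ in each weight.

An \emph{$m$-truncation of width $d$} of $M\in\mathcal P$ over $B_I$ is a
morphism
\[
M\otimes_RB_I\longrightarrow C
\]
in the derived category of graded $B_I$-modules with the following
properties. It is bijective on homology in weights less than $m$. The
complex $C$ is good, lies in $[-d,d]$, and has no homology in weights at
least $m+d$.

We say that $M$ is \emph{truncatable} if there is a $d$ such that, for
each $m\in\mathbb Z$, an $m$-truncation of width $d$ exists whenever $|I|$
is large enough. If $C$ can always be chosen to lie in $[0,d]$, then $M$
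is \emph{positively truncatable}.
\end{definition}

The lower bound on $|I|$ may depend on $m$, but the width depends on
neither $m$ nor $I$.

\begin{lemma}
\label{closure}
The truncatable complexes form a strictly full triangulated subcategory of
$\mathcal P$. It is stable under $-\otimes_kV$ for each graded vector
space $V$ that is bounded below and of finite rank in each weight.
Extensions of positively truncatable complexes are positively truncatable.
\end{lemma}

\begin{proof}
Stability under isomorphisms, shifts, and twists is clear. Let
$f\col M\to M'$ be a morphism of truncatable complexes, with widths $d$
and $d'$. Take an $(m+d')$-truncation $C$ of $M$ and an $m$-truncation
$C'$ of $M'$.

The fiber of $M\otimes_RB_I\to C$ has a semifree resolution concentrated
in weights at least $m+d'$. The complex $C'$ is isomorphic to one
concentrated in smaller weights, so it receives no nonzero morphism from
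that fiber. Hence $f$ induces a morphism $C\to C'$. Its cone is an
$m$-truncation of the cone of $f$, of width $d+d'+1$.

Applied to a connecting morphism $\Sigma^{-1}M''\to M'$, the construction
gives a truncation that is an extension of truncations of $M'$ and $M''$.
This proves the last assertion.

Finally, $M\otimes_kV$ is a direct sum of twists of $M$, all but finitely
many of which are concentrated in weights at least $m$. Map those to zero,
and truncate the others.
\end{proof}

\begin{lemma}
\label{A truncatable}
The complex $A$ is positively truncatable.
\end{lemma}

\begin{proof}
Choose $d$ greater than all the degrees and weights that occur in the
finite free $R$-complex $K(\bsu;A)$. For $m\le0$ we may take $C=0$, so let
$m\ge1$. Set $b=m+d$, and take $I\supseteq I_0$ with
$|I\smallsetminus I_0|\ge nb$. We abbreviate the subscript $I_0$ to $0$
and omit the subscript $I$.

Over $B_0$ the equation $\dd(W)=e$ has a distinguished solution.
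Subtracting it from $W$ gives an isomorphism of graded $B_0$-algebras
\[
B_0\otimes_{T_0}B\cong B_0\otimes_{Q_0}F\,.
\]
Hence $X\otimes_{T_0}B\cong X\otimes_{Q_0}F$ carries commuting actions of
$B$ and $F$. Choose a graded free resolution $G$ of $F^{<m}$ over $F$,
with $G_0=F$ and with the other terms in weights at least $m$. Set
\[
C=\big((X\otimes_{T_0}B)\otimes_FG\big)^{<b}
\cong(X\otimes_{Q_0}G)^{<b}\,.
\]
This is a complex of graded $B$-modules, on which $R$ acts through $X$.

By Proposition \ref{stable}, the map $A\otimes_RB\to X\otimes_{T_0}B$ is
bijective on homology in weights less than $b$. The map
$X\otimes_{T_0}B\to C$ is bijective in weights less than $m$.

By the same proposition, the terms of $G$ are free over $Q_0$ below weight
$b$. So, as a complex over $R$, we have
$C\simeq(X\lot_{Q_0}F^{<m})^{<b}$. The module $F^{<m}$ has a finite
filtration with subquotients $k(-j)$, where $0\le j<m$. Also,
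\[
X\lot_{Q_0}k\simeq K(\bsa_{I_0};X)\simeq K(\bsu;A)\,.
\]
Thus $X\lot_{Q_0}F^{<m}$ is perfect over $R$, lies in $[0,d]$, and has no
homology in weights at least $b$. It is therefore isomorphic to $C$ over
$R$, and $C$ is the desired truncation.
\end{proof}

\begin{theorem}
\label{truncation}
The complex $R$ is truncatable.

Furthermore, there is an integer $d$ with the following property. For
every punctual module $N$ there exist, after enlarging the index set, a
good complex $C$ lying in $[0,d]$ and a morphism $C\to N$ in the derived
category that is surjective on $\HH_0$.
\end{theorem}

\begin{proof}
By Lemmas \ref{summand}, \ref{closure}, and \ref{A truncatable}, the
complex $M=R\oplus\Sigma L'$ is positively truncatable. If $C$ is an
$m$-truncation of it, then the composite
\[
C\longrightarrow C^{<m}\simeq(M\otimes_RB_I)^{<m}
\longrightarrow B_I^{<m}
\]
is surjective on $\HH_0$. For a suitable $m$, and for every enlargement
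$I$ of the index set, $N$ is a quotient of a finite sum of copies of
$B_I^{<m}$. The second assertion follows.

The direct summands of objects of a triangulated subcategory again form a
triangulated subcategory. Each $R\otimes_kV$ is a summand of the
truncatable complex $M\otimes_kV$. Hence every object of $\mathcal P$ is a
summand of a truncatable one; that is, the truncatable complexes are
\emph{dense} in $\mathcal P$.

Thomason \cite[(2.1)]{Th} proved that an object of an essentially small
triangulated category belongs to a given dense, strictly full triangulated
subcategory if its class in the Grothendieck group comes from that
subcategory. So it suffices to find a truncatable complex of class $[R]$
in $\operatorname K_0(\mathcal P)$.

The graded Euler characteristic of $k\otimes_RA$ is
$(1-t)^\nu(1-t^{2n-1})$, a unit of $\mathbb Z[[t]]$. Write its inverse as
the difference of the Hilbert series of graded vector spaces $V_0$ and
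$V_1$. The complex $A\otimes_k(V_0\oplus\Sigma V_1)$ is truncatable. The
sum of its terms of even degree is isomorphic to the direct sum of $R$ and
its terms of odd degree. Its class is therefore $[R]$.
\end{proof}

\section{Amplitude of good complexes}
\label{Amplitude}

In this section modules and morphisms are not required to be graded. We
show that the complexes in the second part of Theorem \ref{truncation} can
be replaced by modules.

\begin{theorem}
\label{modules}
After enlarging the index set, every punctual module is a quotient of a
punctual module that is free over $R$.
\end{theorem}

The proof is given at the end of the section. It rests on the fact that
all the relations of $B_I$ disappear when a new variable is added and
inverted.

\begin{chunk}
\label{generic}
Fix $I$, and let $\bsy=y_1,\dots,y_t$ be the list of all the variables
$s_i$ and $W_\alpha$ of $B_I$. Thus $B_I$ is a quotient of the polynomial
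ring $R[\bsy]$. Add one index to $I$. Call the new variable $s$, the new
Koszul generator $\xi$, and the resulting ring $B'$.

The universal chain over $B'$ has the form $W+\xi W'$, where $W$ and $W'$
involve only the old Koszul generators. The relations of $B'$ read
\[
sW'=e-\dd(W)\qquad\text{and}\qquad\dd(W')=0\,.
\]
When $s$ is inverted, the first relation determines $W'$ and implies the
second. Hence
\[
B'[s^{-1}]=R[\bsy][s,s^{-1}]\,.
\]

Let $\mathcal U$ be the full subcategory of the derived category of $B'$
consisting of the complexes whose total homology is finite over $k[s]$.
For $U,U'\in\mathcal U$, morphisms localize:
\begin{equation}
\label{localize}
\Hom(U,U')[s^{-1}]\cong\Hom(U[s^{-1}],U'[s^{-1}])\,.
\end{equation}

Let $q$ be a power of $p$, and set $\cH=k[\bsy]/(y_1^q,\dots,y_t^q)$. For
a finite free complex $M$ over $R$, form the complex of
$B'[s^{-1}]$-modules
\[
\Theta(M)=M\otimes_k\cH[s,s^{-1}]\,.
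\]
It is the localization of an object of $\mathcal U$. Indeed, choose a
subcomplex of finite $B'$-modules that generates it. The $y_i$ and the
coefficients of $W'$ act nilpotently on this subcomplex, so it is finite
over $k[s]$.

Let $\cX$ be a set of good complexes over $B_I$. A \emph{model of $M$ over
$\cX$} is an object $U\in\mathcal U$ such that $U[s^{-1}]\simeq\Theta(M)$
and $K(s;U)$ is an iterated extension of complexes from $\cX$.
\end{chunk}

\begin{lemma}
\label{models}
The following hold in the notation of {\rm\ref{generic}}.
\begin{enumerate}[\rm(1)]
\item
If $M'$ and $M''$ have models over $\cX$, then so does each extension of
them.
\item
If $Z$ is a good complex over $B_I$ and $q$ is large enough, then the
minimal free resolution of $Z$ over $R$ has a model over $\{Z\}$.
\item
If $M'\oplus M''$ has a model over $\cX$, then so does the fiber of any
morphism $\psi\col M'\to\Sigma M''$.
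\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $U',U''\in\mathcal U$, and consider any extension of $U'[s^{-1}]$
and $U''[s^{-1}]$. By \eqref{localize}, its connecting morphism, multiplied
by a power of $s$, comes from $\mathcal U$. This multiplication does not
change the isomorphism class of the middle term. So the middle term is the
localization of an extension of $U'$ and $U''$. As $\Theta$ and $K(s;-)$
are exact functors, (1) follows.

(2) The homology of $Z$ is finite and is annihilated by a power of
$(\bsy)$. By the Artin--Rees Lemma, $Z$ is isomorphic in the derived
category of $R[\bsy]$ to a bounded complex $Z'$ of finite modules with the
same property. Take $q$ so large that $y_i^qZ'=0$ for all $i$.

Let $y_i$ act on $Z'\otimes_k\cH$ as $y_i\otimes1+1\otimes y_i$. A
composition series of $\cH$ exhibits this complex as an iterated extension
of copies of $Z'$ over $R[\bsy]$. On the other hand, in characteristic $p$
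we have
\begin{equation}
\label{frobenius}
(y_i\otimes1+1\otimes y_i)^q=0\,.
\end{equation}
So the formula
\[
z\otimes f(\bsy)\longmapsto f(\bsy\otimes1+1\otimes\bsy)\,(z\otimes1)
\]
defines an $R$-linear chain endomorphism of $Z'\otimes_k\cH$. It is
bijective, being unitriangular with respect to the degree of monomials in
$\cH$. It carries the action of $\bsy$ through $\cH$ alone to the action
just defined. (This is the standard tensor identity for the Hopf algebra
$\cH$.)

Let $M$ be the minimal free resolution of $Z$ over $R$. We have shown that
$\Theta(M)$ is an iterated extension of copies of $Z[s,s^{-1}]$ over
$B'[s^{-1}]$. The map $B'\to B_I[s]$ makes $Z[s]$ an object of
$\mathcal U$, with localization $Z[s,s^{-1}]$ and with
$K(s;Z[s])\simeq Z$. The argument for (1) now produces the model.

(3) Let $U$ be a model of $M'\oplus M''$. Choose $U''\in\mathcal U$ with
localization $\Theta(M'')$. By \eqref{localize} there is a morphism
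$U''\to U$ that localizes to the inclusion of this summand, multiplied by
a power of $s$. Complete it to an exact triangle
\[
U''\longrightarrow U\longrightarrow U'\xrightarrow{\ \phi\ }\Sigma U''\,.
\]
Then $U'[s^{-1}]\simeq\Theta(M')$ and $\phi[s^{-1}]=0$. Choose
$\widetilde\psi\col U'\to\Sigma U''$ that localizes to $\Theta(\psi)$
times a power of $s$. For $r\ge1$ set
\begin{equation}
\label{perturb}
U_r=\text{fiber of }\big(\phi+s^r\widetilde\psi\col U'\to\Sigma U''\big)\,.
\end{equation}
The complex $U_r[s^{-1}]$ is isomorphic to $\Theta$ of the fiber of
$\psi$. Multiplication by $s$ is null-homotopic on a Koszul complex
$K(s;-)$, so $K(s;U_r)\simeq K(s;U)$. Thus each $U_r$ is a model of the
fiber of $\psi$.
\end{proof}

When the fiber of $\psi$ is zero, this construction lowers amplitude. The
exponent $r$ then gives control over one Betti number.

\begin{lemma}
\label{descent}
Assume that the complexes in $\cX$ lie in $[0,c]$, and that
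$\Sigma^{j+1}R\oplus\Sigma^jR$ has a model $U$ over $\cX$. There exist
good complexes $U_r$ over $B'$, for $r\ge1$, such that
\begin{enumerate}[\rm(1)]
\item
$U_r$ lies in $[0,c-1]$ and $K(s;U_r)\simeq K(s;U)$;
\item
$\beta_j(U_r)\ge r$, while for $i\ne j$ the numbers $\beta_i(U_r)$ are
bounded independently of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $M'=\Sigma^{j+1}R$, $M''=\Sigma^jR$, and $\psi$ the identity in
\eqref{perturb}. Then $U_r[s^{-1}]=0$, so $\HH(U_r)$ has finite rank over
$k$, and $s$ is nilpotent on it.

On a nonzero module, a nilpotent operator has nonzero kernel and cokernel.
The complex $K(s;U_r)\simeq K(s;U)$ is good and lies in $[0,c]$. The
homology sequence of the Koszul complex therefore shows that $U_r$ has
punctual homology and lies in $[0,c-1]$. The same sequence for
$k\lot_RU_r$ shows that this complex has bounded homology. Thus $U_r$ is
good.

Set $H'_i=\HH_i(k\lot_RU')$ and $H''_i=\HH_i(k\lot_R\Sigma U'')$. These
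are finite $k[s]$-modules that do not depend on $r$, and there are exact
sequences
\[
H'_{i+1}\longrightarrow H''_{i+1}\longrightarrow\HH_i(k\lot_RU_r)
\longrightarrow H'_i\longrightarrow H''_i\,.
\]
For $i\ne j+1$ the modules $H'_i$ and $H''_i$ are torsion, so they have
finite rank over $k$. For $i=j+1$ they are nonzero and free modulo torsion.
On these free quotients $\phi$ induces zero and $\widetilde\psi$ induces
an injection. Hence the kernel of $H'_{j+1}\to H''_{j+1}$ lies in the
torsion submodule, and the cokernel has rank at least $r$ over $k$. This
gives (2).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{modules}}]
For $c\ge0$ consider the following two statements.
\begin{enumerate}
\item[$(\mathrm a_c)$]
For every punctual module $N$ there exist, after enlarging the index set,
a good complex $Z$ lying in $[0,c]$ and a morphism $Z\to N$ that is
surjective on $\HH_0$.
\item[$(\mathrm b_c)$]
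For each $j\in[0,c]$ there is a sequence of good complexes lying in
$[0,c]$, along which $\beta_j$ tends to infinity and the other Betti
numbers are bounded.
\end{enumerate}
The theorem is $(\mathrm a_0)$. We prove both statements by descending
induction on $c$.

\emph{They hold for large $c$.}
For $(\mathrm a_c)$ this is Theorem \ref{truncation}. For $(\mathrm b_c)$,
set $M=R\oplus\Sigma L'$ as in Lemma \ref{summand}. By \ref{xbar} and
Lemma \ref{models}(1),(2), the complex $M\oplus\Sigma M$ has a model over
a finite set of complexes $\Sigma^i\overline X$ with $i\ge0$. Apply Lemma
\ref{models}(3) with $M''=\Sigma L'$, and with $\psi$ the projection of
$R\oplus\Sigma R\oplus\Sigma^2L'$ onto its last summand. We get a model of
$R\oplus\Sigma R$.

Lemma \ref{descent} now gives good complexes $U_r$, all lying in some
interval $[0,c_0]$, for which only $\beta_0$ is unbounded. Let $c\ge2c_0$.
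For $0\le j\le c_0$ use the complexes $\Sigma^jU_r$. For $c_0\le j\le c$
use the good complexes $\Sigma^j\RHom_R(U_r,R)$.

\emph{The inductive step.}
Assume $(\mathrm a_c)$ and $(\mathrm b_c)$ for some $c\ge1$. Fix $N$, and
choose $Z\to N$ as in $(\mathrm a_c)$. Any finite set of good complexes
may be regarded over a common ring $B_I$.

We first note that, along the $j$th sequence in $(\mathrm b_c)$, the
minimal resolution $M$ is the direct sum of a complex of bounded total
rank and copies of $\Sigma^jR$. Indeed, write $M_j=R\otimes_kV$. The
subspace $V_1=\{v\in V\mid\dd(v)=0\}$ has bounded codimension, and
$\dd(M_{j+1})\subseteq R\otimes_kV_2$ for a subspace $V_2$ of bounded
dimension. Let $V_3$ be a complement of $V_1\cap V_2$ in $V_1$. It has
bounded codimension in $V$, and it has a complement in $V$ containing
$V_2$. Thus $\Sigma^j(R\otimes_kV_3)$ is a direct summand of $M$.

In particular, $\chi$ takes values of both signs on good complexes lying
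in $[0,c]$. We replace $Z$ by a direct sum of one or more copies of $Z$
and copies of such a complex, so that $\chi(Z)=0$.

For $0\le j<c$ set $\Pi_j=\Sigma^jR\oplus\Sigma^{j+1}R$. Take $Z'$ from
the $j$th sequence and $Z''$ from the $(j+1)$st. Let their free summands
have large ranks $\rho'$ and $\rho''$, with complements of total rank at
most a fixed number $b$. The direct sum of $|\chi(Z'')|$ copies of $Z'$
and $|\chi(Z')|$ copies of $Z''$ has Euler characteristic zero. Its
minimal resolution is the direct sum of
\[
\rho=(\rho'-b)(\rho''-b)
\]
copies of $\Pi_j$ and a complex of total rank at most $4b(\rho'+\rho'')$.
For large $\rho'$ and $\rho''$, the latter number is less than
$\rho/(2c)$.

Passing to multiples of these complexes, we arrange that $\rho$ is the
same for all $j$ and exceeds $2\sum_i\beta_i(Z)$. We add them all to $Z$.
The new complex $Z$ still satisfies $(\mathrm a_c)$ for $N$, and its
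minimal resolution has the form
\begin{equation}
\label{ample}
G\oplus\bigoplus_{j=0}^{c-1}\Pi_j^{\,\rho}\,,
\qquad\text{with}\quad\chi(G)=0\quad\text{and}\quad\sum_ig_i<\rho\,.
\end{equation}
Here $G$ is a free complex in degrees $0,\dots,c$, and $g_i=\rank_RG_i$.
By Lemma \ref{models}(2), the complex \eqref{ample} has a model over
$\{Z\}$.

We apply Lemma \ref{models}(3) for $i=c,c-1,\dots,1$ in turn. At step $i$
the complex is the direct sum of $G_{\le i}$ and a complex with zero
differential. Take $M''$ to be a summand $\Sigma^{i-1}R^{g_i}$ of the
latter, and take $\psi$ to be the projection of the complementary summand
onto $\Sigma^iG_i\cong\Sigma M''$. Passing to the fiber removes $M''$ and
replaces $G_{\le i}$ by $G_{\le i-1}$.

We arrive at a complex with zero differential that has a model over
$\{Z\}$. If $\gamma_0,\dots,\gamma_c$ are its ranks, then for $i<c$ we
have
\[
\gamma_i-\gamma_{i-1}+\dots\pm\gamma_0
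=\rho-g_{i+1}+g_i-\dots\pm g_0>0\,.
\]
For $i=c$ the left-hand side equals $\pm\chi(G)=0$. So this complex is a
direct sum of copies of $\Pi_0,\dots,\Pi_{c-1}$, and each of them occurs.
By Lemma \ref{models}(3) we may cancel any summand $\Pi_i$. Hence each
single $\Pi_j$ with $0\le j<c$ has a model over $\{Z\}$.

Lemma \ref{descent} now yields $(\mathrm b_{c-1})$. For any one of the
resulting complexes $U_r$, the complex $K(s;U_r)$ is an iterated extension
of copies of $Z$. We thus have morphisms
\[
U_r\longrightarrow K(s;U_r)\longrightarrow Z\longrightarrow N\,.
\]
The fibers of the first two have no homology in negative degrees, so all
three are surjective on $\HH_0$. This proves $(\mathrm a_{c-1})$.
\end{proof}

\section{Uniform covers}
\label{Uniform covers}

Theorem \ref{modules} enlarges the index set, and it gives no bound on
annihilators. We now remove both defects by assembling a cover of
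$B_I^{<r}$ from covers that involve boundedly many indices. The assembly
is the usual induction over matching objects. The idea that a structure of
bounded weight is determined by subsets of bounded size is familiar from
the theory of FI-modules \cite{CEFN}.

\begin{proposition}
\label{uniform}
For each $r\ge1$ there is an integer $f(r)\ge r$ such that, whenever $|I|$
is large enough, $B_I^{<r}$ is a quotient of a finite $B_I^{<f(r)}$-module
that is free over $R$.
\end{proposition}

\begin{proof}
Write $I=I_1\sqcup\Omega$ with $|I_1|=nr+1$, and set $\rho=(n+1)r$. By a
\emph{diagram} we mean a family of vector spaces $\Psi(J)$, for
$J\subseteq\Omega$, with compatible maps $\Psi(J)\to\Psi(J')$ for
$J'\subseteq J$. Set
\[
\mathrm M\Psi(J)=\varprojlim_{J'\subsetneq J}\Psi(J')\,,
\]
so that $\mathrm M\Psi(\varnothing)=0$. We study the diagram of
$B_I$-modules $\Phi(J)=B_{I_1\cup J}^{<r}$.

\emph{The map $\Phi(J)\to\mathrm M\Phi(J)$ is surjective for all $J$, and
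it is bijective for $|J|>\rho$.}

To prove this, attach to a diagram $\Psi$ and a set $J$ the alternating
complex
\[
0\to\Psi(J)\to\bigoplus_{i\in J}\Psi(J\smallsetminus\{i\})\to
\bigoplus_{i<i'}\Psi(J\smallsetminus\{i,i'\})\to\dots\to
\Psi(\varnothing)\to0\,.
\]
The cycles in its second term form $\mathrm M\Psi(J)$. Call $\Psi$
\emph{regular} if each such complex is exact except possibly at $\Psi(J)$,
and is exact there as well when $|J|>\rho$. Long exact sequences show that
regular diagrams are closed under extensions and under cokernels of
monomorphisms. It suffices to show that $\Phi$ is regular.

The filtrations and resolutions in Proposition \ref{stable}(2) are
compatible with the maps that decrease the index set. So it is enough to
treat the diagrams formed by the individual terms of the complexes
\[
\big(T_{I_1\cup J}\otimes_{Q_{I_1\cup J}}L^{(j)}_{I_1\cup J}\big)^{<r}
\qquad\text{for}\quad j<r\,.
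\]
Such a term has a basis consisting of products of a basis element of $R$,
fewer than $r$ variables $s_i$, and $j$ iterated degeneracies of elements
$v_\alpha$. Define the support of a product to be the set of indices in
$\Omega$ that occur in it. It has at most $\rho$ elements. The map for
$J'\subseteq J$ keeps the products supported in $J'$ and kills the others.

The alternating complex therefore splits into one summand for each product
supported in $J$. That summand is exact unless the support equals $J$, in
which case it is concentrated in the first term. This proves the claim. It
follows that $\Phi(\Omega)=B_I^{<r}$ is the limit of the $\Phi(J)$ with
$|J|\le\rho$.

Next we construct punctual $B_I$-modules $G(J)$, for $|J|\le\rho$, that
are free over $R$ and form a diagram mapping to $\Phi$. Proceeding by
induction on $|J|$, we choose a surjection
\begin{equation}
\label{reedy}
G(J)\longrightarrow\Phi(J)\times_{\mathrm M\Phi(J)}\mathrm MG(J)\,.
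\end{equation}
We claim that there are integers $c_j$ and $r_j\ge r$, independent of $I$,
with the following property. If $|I|\ge c_j$, then each $G(J)$ with
$|J|\le j$ can be chosen to be a module over $B_{I(J)}^{<r_j}$, for some
$I(J)\subseteq I$ with $|I(J)|\le c_j$.

Indeed, set $c_{-1}=0$ and $r_{-1}=r$. For $|J|=j$ the target of
\eqref{reedy} is a finite module over $B_{I'}^{<r_{j-1}}$, where $I'$ is
any subset of $I$ containing $I_1$, $J$, and the sets $I(J')$ for
$J'\subsetneq J$. We may take $|I'|=|I_1|+j+2^jc_{j-1}$. By Theorem
\ref{modules}, the module $B_{I'}^{<r_{j-1}}$ is a quotient of a finite
$R$-free module over $B_{I''}^{<r_j}$, for some $r_j\ge r_{j-1}$ and some
$I''\supseteq I'$. The numbers $r_j$ and $c_j=|I''|$ can be chosen to
depend only on $r_{j-1}$ and $|I'|$. If $|I|\ge c_j$, then we may rename
indices so that $I''\subseteq I$. A finite direct sum of copies of this
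cover serves as $G(J)$.

Since $\Phi(J)\to\mathrm M\Phi(J)$ is surjective, so is
$G(J)\to\mathrm MG(J)$. Let $N(J)$ be the kernel of the latter map.
Consider a family of sets of size at most $\rho$ that is closed under
taking subsets. Removing a maximal member $J$ induces a surjection on the
limits of $G$, with kernel $N(J)$. By induction on $|J|$, the module
$\mathrm MG(J)$ is free over $R$, and hence so is $N(J)$.

Thus $G=\varprojlim_{|J|\le\rho}G(J)$ is finite free over $R$ and maps
onto $G(\varnothing)$. It is annihilated by $B_I^{\ge r_\rho}$. The
composite $G\to\Phi(\Omega)\to\Phi(\varnothing)$ is surjective, so the
image of $G$ in the local ring $\Phi(\Omega)=B_I^{<r}$ is the unit ideal.
Set $f(r)=r_\rho$.
\end{proof}

\section{Square-zero extensions}
\label{Square-zero extensions}

We keep the hypotheses of \ref{setup}. The flat algebra will be a
square-zero extension of $B_I^{<m}$, for large $m$ and $I$.

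\begin{theorem}
\label{algebra}
There exist a set $I$ and a local $B_I$-algebra $S$ with residue field
$k$, such that $S$ is finite free over $R$ and the elements $\bsa_I$ map
into the maximal ideal of $S$.
\end{theorem}

\begin{proof}
We begin by fixing the constants. By Theorem \ref{truncation}, the complex
$R$ is truncatable, with some width $d\ge1$. Choose $d'$ with
$R^{\ge d'}=0$. With $f$ as in Proposition \ref{uniform}, set
\[
r_0=d\,,\qquad r_{i+1}=f(r_i+d')\,,\qquad m=r_{2d}\,.
\]
Now choose $I$ so large that three conditions hold for $B=B_I$. First, $R$
has an $m$-truncation $B\to C$ of width $d$. Second, Proposition
\ref{uniform} applies to $r_i+d'$ for all $i<2d$. Third, $B$ is free over
$R$ below weight $2m$; this is possible by Proposition \ref{stable}.

For $r\ge1$ set $B^{[r]}=B^{\ge m}/B^{\ge m+r}$. This is a module over
$B^{<r}$. Let $\delta_r\col B^{<m}\to\Sigma B^{[r]}$ be the connecting
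morphism of the exact sequence
\[
0\longrightarrow B^{[r]}\longrightarrow B^{<m+r}\longrightarrow
B^{<m}\longrightarrow0\,.
\]
A \emph{patch of size $r$} is a morphism $\gamma\col B^{[r]}\to D$ in the
derived category of $B^{<r}$, such that the fiber $E(\gamma)$ of
$\Sigma\gamma\circ\delta_r$ is perfect over $R$. No grading is imposed on
$D$. There is a morphism of exact triangles
\begin{equation}
\label{patch}
\begin{array}{ccccccc}
B^{[r]}&\to&B^{<m+r}&\to&B^{<m}&\to&\Sigma B^{[r]}\\
\downarrow&&\downarrow&&\|&&\downarrow\\
D&\to&E(\gamma)&\to&B^{<m}&\to&\Sigma D
\end{array}
\end{equation}
which shows that $\HH(D)$ has finite rank over $k$. For $r'\ge r$,
composition with $B^{[r']}\to B^{[r]}$ turns $\gamma$ into a patch of size
$r'$, with the same $D$ and $E(\gamma)$.

The truncation provides a patch of size $r_0$ with $D$ lying in $[-d,d]$.
Indeed, replace $C$ by $C^{<m+d}$ and represent $B\to C$ by a homogeneous
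chain map. Its restriction is a map $\gamma\col B^{[d]}\to C^{\ge m}$ of
complexes of $B^{<d}$-modules. As $B^{<m}\to C^{<m}$ is a
quasiisomorphism, $E(\gamma)\simeq C$.

We improve the patch in at most $2d$ steps, each of which changes its size
from $r_i$ to $r_{i+1}$. In describing a step we write $r=r_i$ and
$r'=r+d'$. We also fix a surjection $G\to B^{<r'}$, where $G$ is a finite
$B^{<r_{i+1}}$-module that is free over $R$.

\emph{Suppose that the lowest homology of $D$ is in degree $j<0$.}
Generators of $\HH_j(D)$ give a morphism $\Sigma^j(B^{<r})^a\to D$, hence
a morphism $\Sigma^jG^a\to D$ that is surjective on $\HH_j$. Let $D'$ be
its cone, and let $\gamma'$ be the composite of $\gamma$ with $D\to D'$.
By the octahedral axiom, $E(\gamma')$ is an extension of $E(\gamma)$ and
$\Sigma^{j+1}G^a$. So $\gamma'$ is a patch, and $D'$ lies in $[j+1,d]$.
After at most $d$ such steps, $D$ lies in $[0,d]$.

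\emph{Suppose that $D$ lies in $[0,j]$ with $j\ge1$.}
By \eqref{patch}, the complex $E(\gamma)$ lies in $[0,j]$ and
$\HH_j(D)\cong\HH_j(E(\gamma))$. Project the minimal free resolution of
$E(\gamma)$ onto its term $R^a$ of degree $j$. We obtain a morphism
\[
\lambda\col D\longrightarrow E(\gamma)\longrightarrow\Sigma^jR^a
\]
in the derived category of $R$, and it is injective on $\HH_j$.

Regard $\gamma$ as a patch of size $r'$. We claim that $\lambda\gamma=0$.
By \eqref{patch}, this morphism factors through the surjection
$B^{<m+r'}\to B^{<m+r}$. Choose a graded map $R\otimes_kV\to B$ that is
bijective in weights less than $m+r'$. The free module
$R\otimes_kV^{<m+r}$ is concentrated in those weights, by the choice of
$d'$, so the surjection factors through it. A free module has no nonzero
morphism to $\Sigma^jR^a$, and the claim follows.

By adjunction, $\lambda$ corresponds to a morphism
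\[
\lambda^\sharp\col D\longrightarrow\Sigma^j\RHom_R(B^{<r'},R^a)
\]
over $B^{<r'}$. It satisfies $\lambda^\sharp\gamma=0$ and is injective on
$\HH_j$. Set $G'=\Hom_R(G,R^a)$. This $B^{<r_{i+1}}$-module is free over
$R$ and represents $\RHom_R(G,R^a)$. Compose $\lambda^\sharp$ with the
morphism induced by $G\to B^{<r'}$. We get $\mu\col D\to\Sigma^jG'$, which
again is injective on $\HH_j$ and satisfies $\mu\gamma=0$.

The fiber $D'$ of $\mu$ lies in $[0,j-1]$, and $\gamma$ lifts to a
morphism $\gamma'$ with target $D'$. The complex $E(\gamma')$ is an
extension of $\Sigma^{j-1}G'$ and $E(\gamma)$, so $\gamma'$ is a patch.

After at most $d$ steps of the second kind, $D$ is a module. The size of
the patch is then at most $m$, and we may take it equal to $m$. We now
have a finite $B^{<m}$-module $D$ and a homomorphism
$\gamma\col B^{\ge m}/B^{\ge2m}\to D$. Because $B^{\ge m}D=0$, the set
\[
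\{(b,-\gamma(b))\mid b\in B^{\ge m}/B^{\ge2m}\}
\]
is an ideal of the trivial extension $B^{<2m}\ltimes D$. Let $S$ be the
quotient ring.

The ring $S$ is a $B$-algebra, and it is a square-zero extension of
$B^{<m}$ by $D$. Hence it is local with residue field $k$, and the
elements $\bsa_I$ are nilpotent in it. As a module, $S$ is the pushout of
$B^{[m]}\to B^{<2m}$ along $\gamma$, so it is isomorphic to $E(\gamma)$.
It is therefore perfect over $R$, and thus finite free.
\end{proof}

\section{Flat local homomorphisms}
\label{Flat local homomorphisms}

We return to the notation of the Introduction, and prove the results
stated there.

\begin{proof}[Proof of Theorem {\rm II}]
If $p=2$, then $z=0$ and there is nothing to prove. Let $p$ be odd. By
Cohen's Structure Theorem, $R$ contains a copy of its residue field $k$.
Let $x_1,\dots,x_\nu$ be the generators of $\fm$ that define $K^R$, and
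choose $N$ with $\fm^N=0$. Write $z=\sum z_\beta\zeta_\beta$ in the
standard basis of $K^R_{n-1}$. The ring
\[
R'=R[u_1,\dots,u_\nu]/(u_1^2-x_1,\dots,u_\nu^2-x_\nu)
\]
is local with residue field $k$, and it is finite free over $R$.

Take indeterminates $u_i$ and $Z_\beta$ of weight $1$ over $k$. Form the
chain $Z=\sum Z_\beta\zeta_\beta$ in the Koszul complex on
$u_1^2,\dots,u_\nu^2$. Let $R^\circ$ be the quotient of $k[u_i,Z_\beta]$
by the elements $u_i^{2N}$, the ideal $(Z_\beta)^{p-1}$, and the
coefficients of $\dd(Z)$. This is a graded $k$-algebra of finite rank. The
assignments $u_i\mapsto u_i$ and $Z_\beta\mapsto z_\beta$ define a
homomorphism $R^\circ\to R'$.

Set $K=K(\bsu;R^\circ)$. Let
$\theta\col K(u_1^2,\dots,u_\nu^2;R^\circ)\to K$ be the morphism of DG
algebras with $\theta(\zeta_i)=u_i\xi_i$. The coefficients of the cycle
$e=\theta(Z)$ have weight $n$ and lie in the ideal
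$\fe^\circ=(Z_\beta)$, which satisfies \ref{setup}(a).

To verify \ref{setup}(b), we show that the chain maps $1\otimes\theta$ and
$\theta\otimes1$ to $K\otimes_{R^\circ}K$ are homotopic over $R^\circ$.
For one variable, a homotopy is given by $1\mapsto0$ and
$\zeta\mapsto\xi\otimes\xi$. The general case follows by taking tensor
products. As $Z$ is a cycle with coefficients in $\fe^\circ$, its image
under the homotopy is an element $h$ as required.

Theorem \ref{algebra} now yields a local algebra $S^\circ$ with residue
field $k$, finite free over $R^\circ$. It also yields elements $\bss$ of
the maximal ideal of $S^\circ$ such that $e$ bounds in
$K(\bsu,\bss;S^\circ)$. Set
\[
S=R'\otimes_{R^\circ}S^\circ\,.
\]
This ring is nonzero and finite free over $R'$, hence over $R$. It is
local with residue field $k$, being a quotient of $R'\otimes_kS^\circ$.
There are morphisms of DG algebras
\[
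K^R\longrightarrow K(\bsu,\bss;S)\longrightarrow K^S\,.
\]
The first sends $\zeta_i$ to $u_i\xi_i$, so it takes $z$ to the image of
$e$, which is a boundary. The second exists because $\bsu$ and $\bss$ lie
in the maximal ideal of $S$. The last assertion of the theorem follows
from \eqref{natural}.
\end{proof}

\begin{corollary}
\label{all cycles}
Let $(R,\fm,k)$ be an artinian local ring of prime characteristic $p$ with
$\fm^{p-1}=0$. There is a finite flat local homomorphism $\vf\col R\to S$,
bijective on residue fields, such that $\pi_n(\vf)\circ\sigma_n=0$ for
every odd $n\ge3$.
\end{corollary}

\begin{proof}
Choose finitely many cycles whose classes span the homology of $K^R$ in
positive even degrees. Their coefficients lie in $\fm$, so Theorem II
applies to each of them. Let $S$ be the tensor product over $R$ of the
resulting algebras. It is finite free over $R$, and local with residue
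field $k$. The map $R\to S$ factors through each of those algebras, so the
assertion follows from the functoriality of $\pi_n$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm I}]
By Lemma \ref{detection} the map $\sigma_3$ is surjective. So the
homomorphism $\vf$ of Corollary \ref{all cycles} has $\pi_3(\vf)=0$.

The exact sequence (A) shows that (i) implies (ii). For the homomorphism
just chosen it gives $\ve_3(S)=\ve_3(S/\fm S)$. Thus (ii) forces
$\ve_3(R)=0$, which is (iii). If (iii) holds, then $\pi_n(R)=0$ for all
$n\ge3$; see \cite[\S7]{res}. By (A), the map $\pi_2(\vf)$ is injective
for every flat $\vf$, so (i) holds.
\end{proof}

Combining Corollary \ref{all cycles} with Lemma \ref{detection} and the
exact sequence (A), we obtain the examples from the Introduction.

\begin{corollary}
\label{square zero}
Let $k$ be a field of odd characteristic. The ring
$R=k[x_1,\dots,x_\nu]/(x_1,\dots,x_\nu)^2$ has a finite flat local
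extension $S$ with
\[
\rank\eth_{2i}\ge(2i-2)\binom{\nu+1}{2i-1}
\qquad\text{for all}\quad i\ge2\,.
\]
\end{corollary}

We close with the case that is left open.

\begin{remark}
\label{char zero}
Positive characteristic is used in an essential way only in
\eqref{frobenius}. In characteristic zero, Proposition \ref{seed} holds
with $p$ replaced by any integer $p'\ge2$ for which $\fe^{p'-1}=0$. The
other arguments in Sections \ref{Universal algebras}, \ref{Truncations},
\ref{Uniform covers}, and \ref{Square-zero extensions} do not involve the
characteristic. A proof of Theorem \ref{modules} in characteristic zero
would therefore refute Andr\'e's Conjecture there as well. We do not have
such a proof.
\end{remark}

\end{document}
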